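# Failure of unique continuation for smooth sub-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bony proved in 1969 that sub-Laplacians with analytic coefficients have the unique continuation property. We show that in the smooth category it fails on every sub-Riemannian structure that is non-Riemannian on some open set. No potential is needed: an arbitrarily small smooth change of the measure produces a local harmonic function that vanishes on an open set. On every contact manifold, a suitable measure, or a suitable conformal metric with its Popp measure, has eigenfunctions supported in a prescribed small ball. We characterize the structures that admit such localized solutions. It follows that unique continuation for fractional powers of smooth Hörmander operators fails in every dimension $n\ge3$, which answers a question of Burq and Zuily. Approximate controllability and Courant's nodal domain theorem fail as well.

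## 1. Introduction

Let $M$ be a connected smooth $n$-manifold without boundary, with a smooth positive measure $\mu$. Let $X_1,\dots,X_r$ be smooth real vector fields satisfying Hörmander's bracket condition. We write
$$P=\sum_j X_j^*X_j,\qquad \nabla f=(X_1f,\dots,X_rf),$$
with adjoints taken in $L^2(\mu)$. Can a nonzero solution of $Pu=\lambda u$ vanish on an open set?

### 1.1. Previous results

The answer is no if $P$ is elliptic (Aronszajn [3]), if the coefficients are analytic (Bony [6]), or if $n=2$ (Watanabe [16]). There are also positive results for $P+V$ under additional assumptions on the solution, and for Baouendi–Grushin operators [12, 5].

The best negative result is due to Bahouri [4]. For a class of corank-one systems, including the first Heisenberg group, she found a smooth function $a$ such that $\sum X_j^2+a$ does not have local uniqueness. Constructions of this kind (see also [2]) glue complex WKB solutions and give complex potentials. They do not decide the question for $P$ itself, which to our knowledge has remained open. Several theories depend on it.

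- Burq and Zuily [7] prove, for analytic fields on $\mathbb R^n$ and $0<s<1$, that $u=P^su=0$ on an open set implies $u=0$. They state the smooth case as an open question.
- Laurent and Léautaud [14] prove tunneling estimates and approximate controllability for the hypoelliptic wave and heat equations, assuming full or partial analyticity.
- Courant's bound of $k$ nodal domains for a $k$-th eigenfunction is known for analytic coefficients and for $n=2$ [10, 11], and after adding a generic potential [8]. The general bound in [10, 11] is $k+\operatorname{mult}(\lambda_k)-1$.

### 1.2. New results

**Theorem 1.** *For every $n\ge3$ there are two smooth vector fields on $\mathbb R^n$, everywhere linearly independent, bracket generating and polynomial outside a compact set, such that $P=X_1^*X_1+X_2^*X_2$, with Lebesgue measure, has an eigenfunction $0\neq\phi\in C_c^\infty(\mathbb R^n)$. In particular, for every $s>0$, both $\phi$ and $P^s\phi=\lambda^s\phi$ vanish outside a compact set.*

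This is an instance of a general phenomenon. Let $D_x=\operatorname{span}\{X_j(x)\}$, with its sub-Riemannian metric. Let $M_0$ be the dense open set where $\dim D_x$ is locally constant. For $x\in M_0$ the Lie bracket induces a skew form $D_x\times D_x\to T_xM/D_x$. Let $\mathcal C_x$ be its kernel (the Cauchy characteristics), and let $E_x$ be the orthogonal complement of $\mathcal C_x$ in $D_x$.

- A covector $\xi\in T_x^*M$, $x\in M_0$, is **twisting** if $\xi|_{E_x}\ne0$. Equivalently, $\xi^\sharp:=\sum_j\xi(X_j)X_j(x)\notin\mathcal C_x$. This is an open condition.
- A point $x\in M_0$ is **fully twisted** if some smooth vector fields with values in $E$, defined near $x$, satisfy Hörmander's condition at $x$.

Suppose $D_x\ne T_xM$ throughout an open set $U$. Then $D$ is not involutive on any open subset of $U\cap M_0$, so $E_x\neq0$ on a dense open subset of $U$. At such points, all covectors outside a proper subspace are twisting. If $\mathcal C_x=0$, as on a contact manifold, then $x$ is fully twisted and every noncharacteristic covector at $x$ is twisting.

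**Theorem 2 (harmonic functions).** *Let $\rho_0$ be smooth, with $\rho_0(x_0)=0$ and $d\rho_0(x_0)$ twisting. There are smooth measures $\mu'$, arbitrarily $C^\infty$-close to $\mu$ and equal to $\mu$ outside any given neighbourhood of $x_0$, with the following property. The sub-Laplacian $P'$ of $(X,\mu')$ has a smooth real solution of $P'u=0$ near $x_0$ such that*
$$x_0\in\operatorname{supp}u\subset\{\rho_0\ge0\}.$$

Thus a structure of constant rank has unique continuation for all smooth measures **if and only if it is Riemannian**.

For $\kappa\ge0$ and a smooth function $h>0$, let $P_h$ be the sub-Laplacian of the fields $h^{-\kappa/2}X_j$ and the measure $h^{2+\kappa}\mu$. When $\kappa=0$, only the measure changes. When the structure is equiregular of homogeneous dimension $Q$, $\mu$ is Popp's measure and $\kappa=4/(Q-2)$, the measure $h^{2+\kappa}\mu=h^{\kappa Q/2}\mu$ is Popp's measure of the new metric. In that case $P_h$ is the intrinsic sub-Laplacian of a conformal metric.

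**Theorem 3 (eigenfunctions).** *Fix $\kappa\ge0$, an integer $m\ge1$ and a nonempty open set $U\subset M$.*

*(a) If $M$ is closed and $D_x\ne T_xM$ on $U$, then some $P_h$ has an eigenfunction that vanishes on a nonempty open subset of $U$.*

*(b) If $U$ contains a fully twisted point, there is $h$ with $h-1\in C_c^\infty(U)$ such that $P_h$ has $m$ eigenfunctions in $C_c^\infty(U)$ with disjoint supports and the same eigenvalue.*

*(c) If $M$ is closed and has a fully twisted point, then some $P_h$ has an eigenvalue $\lambda_k>\lambda_{k-1}$ of multiplicity at least $m$, and a corresponding eigenfunction with exactly $k+\operatorname{mult}(\lambda_k)-1$ nodal domains. Here $0=\lambda_1<\lambda_2\le\cdots$.*

By (c), Courant's theorem is false for smooth sub-Laplacians, and the bound of [10, 11] is attained. A control supported where an eigenfunction vanishes does not affect the corresponding Fourier coefficient. So in case (b) the heat, wave and Schrödinger equations are not approximately controllable from $M\setminus\overline U$ in any time, however small $U$ is.

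The geometric hypothesis in (b) is sharp.

**Theorem 4.** *The following are equivalent.*

*(i) Fully twisted points are dense in $M$.*

*(ii) Every nonempty open set contains the support of a nonzero $u\in C_c^\infty(M)$ with $|Pu|\le C|u|$ for some $C$.*

The perturbations in Theorem 3 are not claimed to be small. We give no counterexamples for operators that are elliptic on a dense set, such as Grushin operators.

### 1.3. The construction

Call an open set $\Omega$ **admissible** if it is relatively compact, $\emptyset\ne\Omega\ne M$, and
$$\Omega=\bigcup_{i=1}^m\{\rho_i>0\},\qquad \rho_i\in C^\infty(M),$$
where $d\rho_i(x)$ is twisting whenever $x\in\partial\Omega$ and $\rho_i(x)=0$. All our counterexamples come from the next result.

**Theorem 5.** *If $\Omega$ is admissible, there are real functions $u,V\in C^\infty(M)$ with*
$$(P+V)u=0,\qquad u=0\ \text{on }M\setminus\Omega,\qquad\partial\Omega\subset\operatorname{supp}u,\qquad V=0\ \text{on }\{u=0\}.$$

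The proof has three steps. First, the twisting condition yields Gaussian wave packets lying under the flat weight $e^{-1/\rho_i^2}$. After an anisotropic rescaling, this is Hörmander's complex-phase construction [13, Chapters VI and VIII]. Second, we add the packets with random coefficients and take the real part. Superposing peaked approximate solutions is reminiscent of Donaldson [9], but we need no transversality: it suffices that the sum is rarely small. Third, we minimize a penalized energy whose penalty is constant near $u=0$. Its Euler–Lagrange equation has the form $(P+V)u=0$ with $V$ smooth, however singular the nodal set is.

Because $V$ is real, a ground state transform then removes it.

## 2. Tools

For $1<p<\infty$, let $S_k^p$ be the space of $f$ with $X^If=X_{i_1}\cdots X_{i_l}f\in L^p$ for all $|I|=l\le k$. The usual Leibniz and chain rules hold in these spaces, by Friedrichs' lemma. We use three published results. The first two concern functions supported in a fixed compact set and are due to Rothschild and Stein [15, Theorems 13 and 16].

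**(T1)** There is $\epsilon_0>0$, independent of $p$ and $k$, such that $S^p_k$ embeds continuously in the Sobolev space $W^{k\epsilon_0,p}$.

**(T2)** If $f\in S^p_{k+1}$ and $Pf\in S^p_k$, then $f\in S^p_{k+2}$. (Note that $P+\sum X_j^2$ is a combination of the $X_j$.)

**(T3)** (Bony's maximum principle [6].) If $V$ is smooth and real, a smooth solution $f\ge0$ of $(P+V)f=0$ on $M$ is either positive or identically zero.

On a closed manifold, it follows that $P+V$ has compact resolvent and smooth eigenfunctions. Its real ground states have no zeros, since $|f|$ is a ground state whenever $f$ is.

**Localization.** Local questions can be transferred to a closed manifold. Embed a coordinate ball in a torus, take a cutoff $0\le\chi\le1$ supported in the ball, and use the fields $\chi X_j$ and $(1-\chi)\partial_l$. They satisfy Hörmander's condition. With a measure equal to $\mu$ on $\operatorname{supp}\chi$, they define the same operator $P$ in the interior of $\{\chi=1\}$.

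We fix a smooth function $\beta:\mathbb R\to[0,1]$ with $\beta=0$ on $[-\frac12,\frac12]$ and $\beta=1$ outside $(-1,1)$. Distances refer to an auxiliary Riemannian metric.

## 3. Wave packets

**Lemma 6.** *Let $\rho_0(x_0)=0$ with $d\rho_0(x_0)$ twisting, and put $w_0=e^{-1/\rho_0^2}$ on $\{\rho_0>0\}$. For every $y$ near $x_0$ with $\delta:=\rho_0(y)>0$, there is a smooth complex function $b_y$, supported in $B(y,C\delta^2)\subset\{\rho_0>0\}$, such that $b_y(y)=1$ and*
$$|\partial^\nu b_y|\le C_\nu\delta^{-5|\nu|},\qquad \big|\partial^\nu\big(w_0^{-1}P(w_0b_y)\big)\big|\le C_{\nu,N}\,\delta^N$$
*for all $\nu,N$. The constants do not depend on $y$.*

**Proof.** *Step 1: rescaling.* Work in coordinates near $x_0$. Let $Y_1,\dots,Y_k$ be an orthonormal frame of $D$, so that $P=-\sum Y_j^2+\sum c_jY_j$. By the twisting condition, there is a smooth real one-form $\eta$ annihilating $D$ such that the skew matrix $\omega$ and the vector $a$ given by
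$$\omega_{lj}=\eta([Y_l,Y_j])(y),\qquad a_j=2Y_j\rho_0(y)$$
satisfy $\omega a\ne0$ for $y$ near $x_0$.

Choose invertible matrices $A_y$, smooth in $y$, with $\eta_y\circ A_y=dz_n$. For $z=(z',z_n)$ in the unit ball and $\delta=\rho_0(y)\neq0$, set
$$\Gamma_y(z)=y+A_y(\delta^2z',\delta^4z_n),\qquad Z_j=\delta^2\,\Gamma_y^*Y_j .$$
The first $n-1$ components of $Z_j$ are those of $A_y^{-1}Y_j(\Gamma_yz)$. The last is $\delta^{-2}\eta_y(Y_j(\Gamma_yz))$. Since $\eta_y(Y_j(y))=0$, Taylor's formula shows that $Z_j$ extends smoothly in $(y,z)$ across $\delta=0$. The vectors $Z_j(0)=A_y^{-1}Y_j(y)$ are linearly independent, and
$$dz_n(Z_j(0))=0,\qquad dz_n([Z_l,Z_j](0))=\omega_{lj}.\tag{1}$$
The operator $\delta^4P$ becomes $L=-\sum Z_j^2+\delta^2\sum(c_j\circ\Gamma_y)Z_j$.

Similarly, $\rho_0\circ\Gamma_y=\delta+\delta^2\ell$ with $\ell$ smooth in $(y,z)$. For $\delta>0$ this gives
$$w_0\circ\Gamma_y=w_0(y)\,e^{\psi/\delta},\qquad\psi=\frac{2\ell+\delta\ell^2}{(1+\delta\ell)^2}.\tag{2}$$
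The function $\psi$ is smooth across $\delta=0$, and $Z_j\psi(0)=a_j$. All choices below depend smoothly on $y$ in a small compact neighbourhood of $x_0$.

*Step 2: the phase to second order.* We seek $\varphi(z)=i\xi\cdot z+\frac12\mathsf H(z,z)+O(|z|^3)$, with $\xi$ real and $\operatorname{Re}\mathsf H$ negative definite, such that $\Phi=\psi+\varphi$ satisfies
$$\sum_j(Z_j\Phi)^2=O(|z|^\infty).\tag{3}$$

Put $a'=|a|\,\omega a/|\omega a|$ and $\zeta=a+ia'$. Then $a'\perp a$ and $|a'|=|a|$, so $\sum\zeta_j^2=0$. Choose a real covector $\xi^0$ with $\xi^0(Z_j(0))=a_j'$, and let $\xi=\xi^0+T\,dz_n$ with $T>0$. By (1), $Z_j\Phi(0)=\zeta_j$ for every $T$. So the constant term in (3) vanishes.

The linear term vanishes if $\mathsf H(\mathbf e,\cdot)=\mathbf c$, where
$$\mathbf e=\sum_j\zeta_jZ_j(0),\qquad\mathbf c=-\sum_j\zeta_j\,d\big(Z_j\psi+i\xi(Z_j)\big)(0).$$
By (1), the coefficient of $T$ in $\operatorname{Re}\mathbf c(\bar{\mathbf e})$ is
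$$\sum_{j,l}\operatorname{Im}(\zeta_j\bar\zeta_l)\,(Z_lZ_jz_n)(0)=\sum_{j,l}a_l\,\omega_{lj}\,a_j'=-|a||\omega a|<0.$$
Fix $T$ so large that $\operatorname{Re}\mathbf c(\bar{\mathbf e})<0$.

The vectors $e_1=\operatorname{Re}\mathbf e$ and $e_2=\operatorname{Im}\mathbf e$ are independent. Complete them to a real basis, and put $\mathbf c_l=\mathbf c(e_l)$. In this basis we need $\mathsf H_{1l}+i\mathsf H_{2l}=\mathbf c_l$ for all $l$. For any real $t$, a symmetric solution is
$$\mathsf H_{11}=\mathbf c_1+t,\qquad\mathsf H_{12}=it,\qquad\mathsf H_{22}=-i\mathbf c_2-t,$$
$$\mathsf H_{1l}=i\operatorname{Im}\mathbf c_l,\qquad\mathsf H_{2l}=-i\operatorname{Re}\mathbf c_l\qquad(l\ge3),$$
with the remaining block equal to $-\mathrm{Id}$. Choose $t$ so that $\operatorname{Re}\mathsf H_{11}=\operatorname{Re}\mathsf H_{22}$. Their common value is $\frac12\operatorname{Re}\mathbf c(\bar{\mathbf e})<0$. Thus $\operatorname{Re}\mathsf H$ is diagonal and negative definite.

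*Step 3: higher orders.* Let $\varphi_p$ be the homogeneous part of $\varphi$ of degree $p$. For $p\ge2$, the part of degree $p$ in (3) is $2\,\mathbf e\cdot\partial\varphi_{p+1}$ plus terms already determined. The operator $\mathbf e\cdot\partial$ maps homogeneous polynomials of degree $p+1$ onto those of degree $p$, and has a right inverse that is smooth in $y$. Induction and Borel's lemma with parameters give $\varphi$ satisfying (3). On a fixed ball about $0$ we have $\operatorname{Re}\varphi\le-c|z|^2$.

With $\mathcal T=-2\sum(Z_j\Phi)Z_j+(L\Phi)$, we have
$$\hbar^2e^{-\Phi/\hbar}L(e^{\Phi/\hbar}\alpha)=-\sum_j(Z_j\Phi)^2\alpha+\hbar\,\mathcal T\alpha+\hbar^2L\alpha=:R .$$
The same induction solves $\mathcal T\alpha_0=0$ and $\mathcal T\alpha_{p+1}=-L\alpha_p$ in formal power series in $z$, with $\alpha_0(0)=1$ and $\alpha_{p+1}(0)=0$. By Borel's lemma there is a smooth $\alpha(y,z,\hbar)$ with Taylor series $\sum\hbar^p\alpha_p$ at $(z,\hbar)=0$. We may take it supported in the above ball, with $\alpha(y,0,\hbar)=1$. Then $R$ vanishes to infinite order at $(z,\hbar)=0$, uniformly in $y$.

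Define $b_y\circ\Gamma_y=\alpha(y,z,\delta)e^{\varphi/\delta}$. By (2),
$$\big(w_0^{-1}P(w_0b_y)\big)\circ\Gamma_y=\delta^{-6}R(y,z,\delta)\,e^{\varphi/\delta}.$$
Each derivative in the original coordinates costs at most $C\delta^{-5}$. Since $(|z|+\delta)^{2N}e^{-c|z|^2/\delta}\le C_N\delta^N$, both estimates follow. ∎

## 4. A real approximate solution

Let $\Omega$ be admissible and put $\rho_{\max}=\max_i\rho_i$. Let $w_i=e^{-1/\rho_i^2}$ where $\rho_i>0$, and $w_i=0$ elsewhere. On $\Omega$ define
$$w=\frac1{2m}\sum_iw_i,\qquad s=-\log w,\qquad\rho=s^{-1/2},\qquad\widetilde P=w^{-1}Pw .$$
Since $\log 2\le s-\rho_{\max}^{-2}\le\log 2m$, the smooth function $\rho$ is comparable to $\rho_{\max}$. In particular, $\rho\le C\operatorname{dist}(\cdot,M\setminus\Omega)$.

Call a smooth function on $\Omega$ **moderate** if each of its derivatives, including order zero, is $O(\rho^{-N})$ for some $N$. Call it **flat** if each is $O(\rho^N)$ for every $N$. The product of a moderate and a flat function is flat. A flat function extends by zero to a smooth function on $M$.

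The function $t^{-N}e^{-1/t^2}$ is increasing for small $t>0$. Hence $|\partial^\nu w_i|\le C_\nu\rho^{-3|\nu|}w$. It follows that $w$ is flat, and that $w_i/w$, all real powers of $\rho$, and the coefficients of $\widetilde P$ are moderate. Moreover,
$$|\nabla s|^2\le K\rho^{-6}\tag{4}$$
for some constant $K$.

**Proposition 7.** *There is a real moderate function $v$ such that $\widetilde Pv$ is flat and $\int_\Omega|v|^{-1/2}d\mu<\infty$.*

**Proof.** For dyadic $t\le t_0$, with $t_0$ dyadic, let
$$\Sigma_{i,t}=\{y\in\Omega:\ t/2<\rho_i(y)=\rho_{\max}(y)\le t\}.$$
Cover the compact set $\partial\Omega\cap\{\rho_i=0\}$ by finitely many neighbourhoods in which Lemma 6 applies to $\rho_i$. If $t_0$ is small, they cover every $\Sigma_{i,t}$.

Choose a maximal $ct^5$-separated subset of $\Sigma_{i,t}$. It has $O(t^{-5n})$ points. For each of these points $y$, form the function $(w_i/w)b_y$. On its support, $\rho$ is comparable to $t$. If $c$ is small, then $|b_y|\ge\frac12$ on $B(y,ct^5)$. Also $w_i/w\ge2$ on $\Sigma_{i,t}$.

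List all these functions as $v_1,v_2,\dots$. Add a function $v_0\in C_c^\infty(\Omega)$ equal to $1$ on $\{\rho_{\max}\ge t_0\}$. Then
$$\max_k|v_k(x)|\ge1\qquad(x\in\Omega).\tag{5}$$
The supports form a locally finite family in $\Omega$, and only $O(\rho(x)^{-5n})$ of them contain $x$. By Lemma 6, for any complex numbers with $|c_k|\le1$, the function $v=\operatorname{Re}\sum c_kv_k$ is moderate and $\widetilde Pv$ is flat.

Take the $c_k$ independent and uniformly distributed in the unit disc. By (5), one of the independent summands of $v(x)$ has a probability density bounded by $1$. Hence so does $v(x)$, and $\mathbb E|v(x)|^{-1/2}\le5$. By Tonelli's theorem, $\int_\Omega|v|^{-1/2}<\infty$ almost surely. ∎

## 5. The exact solution: proof of Theorem 5

Take $v$ from Proposition 7 and put $u_0=wv$. We shall find flat real functions $g$ and $V$ such that $u=w(v+g)$ solves $(P+V)u=0$.

### Step 1. A coercive penalty

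Fix a smooth function $G:\mathbb R\to[0,\infty)$ such that
$$G(t)=t^2\ \text{ for }|t+1|\ge\tfrac12,\qquad G=1\ \text{ near }-1,\qquad G(t)>0\ \text{ for }t\ne0.$$
Then $G(t)$ is comparable to $t^2$, and $|G'(t)|\le C|t|$.

Let $\ell>0$ be a constant depending only on $G$, to be specified in Step 3. Put $A=\Lambda\rho^{-6}$, where by (4) we can take $\Lambda$ so large that
$$A\ge1,\qquad A\ge\ell^{-2}|\nabla s|^2 .$$
Let $\mathcal H$ be the completion of $C_c^\infty(\Omega;\mathbb R)$ for the norm $(\int|\nabla f|^2+Af^2)^{1/2}$. By (T1), $\mathcal H$ embeds compactly in $L^2$, and continuously in $L^{p_0}$ for some $p_0>2$. Let $q$ be the exponent conjugate to $p_0/2$, and set
$$\sigma=\varepsilon\rho^{12q},\qquad B=A\,\beta(v/\sigma).$$
The function $B$ is moderate and $0\le B\le A$. It equals $A$ where $|v|\ge\sigma$ and vanishes where $|v|\le\sigma/2$. Furthermore,
$$\int_{|v|<\sigma}A^q\le\int_\Omega A^q\Big(\frac\sigma{|v|}\Big)^{1/2}=\Lambda^q\varepsilon^{1/2}\int_\Omega|v|^{-1/2}.$$
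By Hölder's inequality we can fix $\varepsilon>0$ so small that $\int_{|v|<\sigma}Af^2\le\frac12\|f\|_{\mathcal H}^2$. This gives
$$\int Af^2\le\int\big(|\nabla f|^2+2Bf^2\big)\qquad(f\in\mathcal H).\tag{6}$$

### Step 2. Minimization

On $\mathcal H$ consider
$$J(\gamma)=\int_\Omega\Big(|\nabla\gamma|^2+Bu_0^2\,G(\gamma/u_0)+2\gamma\,Pu_0\Big)d\mu .$$
The middle term is understood to be zero where $B=0$. It is comparable to $B\gamma^2$, with constants depending only on $G$. By (6), $J$ is coercive. It is weakly lower semicontinuous by the compact embedding in $L^2$ and Fatou's lemma.

Let $\gamma$ be a minimizer and put $u=u_0+\gamma$. In the sense of distributions on $\Omega$,
$$Pu+\tfrac12Bu_0\,G'(\gamma/u_0)=0 .$$
Define $H(t)=G'(t)/(2(1+t))$. Since $G$ is constant near $-1$, the function $H$ is smooth and vanishes near $-1$. It equals $t/(1+t)$ for $|t+1|\ge\frac12$. So $H(0)=0$, and $H$ is bounded together with all its derivatives.

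Put $g=\gamma/w$ and $\tau=\beta(2v/\sigma)/v$. The function $\tau$ is moderate and equals $1/v$ on $\operatorname{supp}B$. The equation becomes
$$(P+V)u=0,\qquad V=B\,H(\tau g).\tag{7}$$
At a zero of $u$, either $B=0$ or $\tau g=-1$. In both cases $V=0$. We can also write (7) as
$$\widetilde Pg=-\widetilde Pv-V(v+g),\qquad\text{where }|V(v+g)|\le CA|g|.\tag{8}$$

### Step 3. Decay

We use Widman's hole-filling argument [17]. For $t\ge1$ let
$$\mathcal E(t)=\int_{s>t}\big(|\nabla\gamma|^2+A\gamma^2\big),\qquad\Delta(t)=\mathcal E(t)-\mathcal E(t+\ell).$$
Let $\chi=\min\{1,(s-t)_+/\ell\}$, so that $|\nabla\chi|^2\le A$. The function $1-\chi$ is Lipschitz with compact support in $\Omega$. The inequality $J(\gamma)\le J((1-\chi)\gamma)$ gives
$$\int_{s>t}\big(|\nabla\gamma|^2+B\gamma^2\big)\le C\Delta(t)+C\int_{s>t}|\gamma Pu_0|,$$
where $C$ depends only on $G$. Applying (6) to $\chi\gamma$ gives
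$$\int_{s>t}A\gamma^2\le3\Delta(t)+2\int_{s>t}\big(|\nabla\gamma|^2+B\gamma^2\big).$$
Therefore
$$\mathcal E(t)\le C_0\Delta(t)+C_0\int_{s>t}|\gamma Pu_0|,$$
with $C_0\ge1$ depending only on $G$. Since $A\ge1$, the last term is at most $\frac12\mathcal E(t)+\frac12C_0^2\int_{s>t}|Pu_0|^2$. Hence
$$\mathcal E(t+\ell)\le\Big(1-\frac1{2C_0}\Big)\mathcal E(t)+\frac{C_0}2\int_{s>t}|Pu_0|^2 .$$

We now specify $\ell$ by $e^{-3\ell}=1-1/(2C_0)$. This is not circular, because $C_0$ is independent of $\ell$, $\Lambda$ and $\varepsilon$. Flatness of $\widetilde Pv$ gives $|Pu_0|\le C_Ne^{-s}s^{-N}$, so
$$e^{2(t+\ell)}\mathcal E(t+\ell)\le e^{-\ell}\,e^{2t}\mathcal E(t)+C_Nt^{-N}.$$
Iteration yields $\mathcal E(t)=O(e^{-2t}t^{-N})$ for every $N$. Recall that $g=e^s\gamma$. Summing over the layers $\{j<s\le j+1\}$ and using (4), we obtain
$$\rho^{-N}g,\ \ \rho^{-N}\nabla g\in L^2(\Omega)\qquad\text{for every }N.\tag{9}$$

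### Step 4. Flatness

Let $\mathcal F_k^p$ be the space of functions $f$ on $\Omega$ with $\rho^{-N}X^If\in L^p(\Omega)$ for all $N$ and all $|I|\le k$. It is stable under multiplication by moderate functions.

Consider the cutoffs $\beta(\rho/\epsilon)$ as $\epsilon\to0$. Each of their derivatives is supported in $\{\rho\le\epsilon\}$ and bounded by a fixed power of $\rho^{-1}$, uniformly in $\epsilon$. It follows that extension by zero maps $\mathcal F_k^p$ into $S_k^p$. It also follows that this extension commutes with $P$ when $f\in\mathcal F_1^p$ and $Pf\in\mathcal F^p_0$.

The difference $P(\rho^{-N}f)-\rho^{-N}\widetilde Pf$ is a combination of $f$ and the $X_jf$ with moderate coefficients. Applying (T2) to $\rho^{-N}f$ for every $N$ therefore gives
$$f\in\mathcal F^p_{k+1},\quad\widetilde Pf\in\mathcal F_k^p\quad\Longrightarrow\quad f\in\mathcal F^p_{k+2}.\tag{10}$$

By (9), $g\in\mathcal F_1^2$. If $g\in\mathcal F_1^p$, then (8) and (10) give $g\in\mathcal F_2^p$. By (T1), $g\in\mathcal F_1^{\tilde p}$ for every finite $\tilde p$ with $1/\tilde p>1/p-\epsilon_0/n$. After finitely many steps we get $g\in\mathcal F_1$, where $\mathcal F_k:=\bigcap_{p<\infty}\mathcal F_k^p$.

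Suppose that $g\in\mathcal F_{k+1}$. By the chain rule, Hölder's inequality and $H(0)=0$, both $V=BH(\tau g)$ and $V(v+g)$ lie in $\mathcal F_{k+1}$. Then (8) and (10) give $g\in\mathcal F_{k+2}$. So $g$ lies in every $\mathcal F_k$.

By (T1), all derivatives of $\rho^{-N}g$ are bounded, for every $N$. Thus $g$ is flat. Consequently $V$ and $u=w(v+g)$ are flat. Their extensions by zero are smooth and satisfy $(P+V)u=0$ on $M$.

### Step 5. The support

Suppose that $u=0$ near some $x\in\partial\Omega$. Then $v=-g$ in $\Omega$ near $x$, so $|v|^{-1/2}\ge c\rho^{-n}$ there. Some $\rho_i$ vanishes at $x$ with nonzero differential, so $\Omega$ contains a truncated cone with vertex $x$. Since $\rho\le C\operatorname{dist}(\cdot,x)$, the function $\rho^{-n}$ is not integrable on this cone. This contradicts Proposition 7. Hence $\partial\Omega\subset\operatorname{supp}u$, and Theorem 5 is proved. ∎

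## 6. Admissible sets

**Lemma 8.** *Let $M$ be closed, $\rho_0(x_0)=0$ and $d\rho_0(x_0)$ twisting. Every neighbourhood of $x_0$ contains a compact set $K$ that coincides with $\{\rho_0\le0\}$ near $x_0$ and has admissible complement.*

**Proof.** Take coordinates centred at $x_0$ with $x_1=\rho_0$. Twisting covectors are dense in $T_{x_0}^*M$. Slightly perturb the linear forms $x_2,\dots,x_n,-\sum_jx_j$ to get linear forms $l_1,\dots,l_n$ that are twisting at $x_0$. Then
$$K=\{x_1\le0,\ l_1-\epsilon\le0,\ \dots,\ l_n-\epsilon\le0\}$$
is a simplex of diameter $O(\epsilon)$. For small $\epsilon$, its $n+1$ defining functions $f_i$ have twisting differentials on $K$. Extend them to $M$ as $\chi f_i+1-\chi$, where $0\le\chi\le1$ is supported in the chart and equals $1$ near $K$. The union of their positivity sets is $M\setminus K$. ∎

**Lemma 9.** *Every neighbourhood of a fully twisted point $x_0$ contains the closure of an admissible set.*

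**Proof.** Let $K\subset M_0$, $K\ne M$, be a small compact neighbourhood of $x_0$. Choose finitely many $E$-valued fields $Y_j$, supported in $K$ and bracket generating near $x_0$. For a word $\alpha=(j_1,t_1;\dots;j_k,t_k)$, with $k\ge0$ and $t_i\in\mathbb R$, put
$$\Phi_\alpha=e^{t_kY_{j_k}}\circ\dots\circ e^{t_1Y_{j_1}},\qquad|\alpha|=k+\sum_i|t_i| .$$
By the local Chow–Rashevskii theorem, there are $c>0$ and an open neighbourhood $W\subset K$ of $x_0$ such that each $x\in W$ is sent to $x_0$ by some $\Phi_\alpha$ with $|\alpha|\le c$. Take $f\in C_c^\infty(W)$ with $f(x_0)>c+1$, and set
$$\rho_\alpha=f\circ\Phi_\alpha-|\alpha|-1 .$$
All $\rho_\alpha$ are negative outside $K$, while $\sup_\alpha\rho_\alpha>0$ on $W$.

*Claim. If $\rho_\alpha(x)=0$ and $\rho_{\alpha'}(x)\le0$ for all words $\alpha'$, then $Y_j\rho_\alpha(x)\ne0$ for some $j$.*

Indeed, $x\notin W$, so $\rho_\emptyset(x)=-1$ and $\alpha$ is not empty. Also $t_1\ne0$, since otherwise deleting the first letter would increase $\rho_\alpha(x)$ by $1$. Maximality with respect to $t_1$ now gives $Y_{j_1}\rho_\alpha(x)=\operatorname{sign}t_1$. This proves the claim.

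The words with $|\alpha|\le\max f$ form a compact space $\mathcal A$, and all other words have $\rho_\alpha<-1$. Choose increasing finite sets $\mathcal A_\nu\subset\mathcal A$ that contain the empty word and have dense union. Put $\Omega_\nu=\bigcup_{\alpha\in\mathcal A_\nu}\{\rho_\alpha>0\}$. Then $x_0\in\Omega_\nu\subset K$.

Suppose that no $\Omega_\nu$ is admissible. Then there are $x_\nu\in\partial\Omega_\nu$ and $\alpha_\nu\in\mathcal A_\nu$ with $\rho_{\alpha_\nu}(x_\nu)=0$ and $Y_j\rho_{\alpha_\nu}(x_\nu)=0$ for all $j$. Moreover, $\rho_{\alpha'}(x_\nu)\le0$ for every $\alpha'\in\mathcal A_\nu$. Any limit point of $(x_\nu,\alpha_\nu)$ contradicts the claim. ∎

## 7. Removing the potential

The Dirichlet form of $P_h$ is $\int h^2|\nabla f|^2d\mu$. Therefore
$$P_hf=h^{-2-\kappa}\sum_jX_j^*(h^2X_jf)=h^{-1-\kappa}\big(P(hf)-f\,Ph\big).\tag{11}$$

### Proof of Theorem 2

By localization we may assume that $M$ is closed. Lemma 8 and Theorem 5 give $(P+V)u=0$ with $x_0\in\operatorname{supp}u$, where $u=V=0$ on $\{\rho_0\le0\}$ near $x_0$.

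Let $\chi$ be a cutoff with small support, equal to $1$ near $x_0$. Put $V_\epsilon=\chi\,(1-\beta(\rho_0/\epsilon))V$. Then $V_\epsilon=V$ near $x_0$. Also $V_\epsilon\to0$ in $C^\infty$, because $\chi V$ vanishes to infinite order on $\{\rho_0=0\}$.

Fix a smooth function $W\ge0$, $W\not\equiv0$, that vanishes near $x_0$. The operator $P+W$ is invertible. By (T2) and the closed graph theorem, its inverse is bounded on each $S_k^2$. For small $\epsilon$, a Neumann series in $L^2$ solves
$$(P+W+V_\epsilon)f_\epsilon=-V_\epsilon ,$$
and $f_\epsilon$ is smooth by (T2). For each $k$, the same series shows that $f_\epsilon\to0$ in $S_k^2$. Hence $h=1+\chi f_\epsilon\to1$ in $C^\infty$.

Near $x_0$ we have $(P+V)h=0$. By (11) with $\kappa=0$, it follows that $P_h(u/h)=0$ near $x_0$. Take $\mu'=h^2\mu$. ∎

**Remark.** If the $X_j$ are divergence free, this equation reads $\sum_j(h^2X_j)^2(u/h)=0$. So Bony's theorem also fails for pure sums of squares of smooth fields, arbitrarily close to the standard Heisenberg fields.

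**Lemma 10.** *Let $M$ be closed, $V$ smooth and real, and $\kappa\ge0$. Suppose that $(P+V)u=0$ for some real $u\not\equiv0$ that has a zero. Then there are $\lambda>0$ and a smooth $h>0$ with*
$$(P_h-\lambda)f=h^{-1-\kappa}(P+V)(hf).\tag{12}$$
*The operators $P_h-\lambda$ and $P+V$ have the same number of negative eigenvalues and the same nullity.*

**Proof.** Since $u$ has a zero, it is not a ground state. So the lowest eigenvalue of $P+V$ is some $-\lambda<0$. Let $h_0>0$ be a ground state with $\max h_0=1$. By (11), it suffices to find a positive solution of
$$(P+V)h+\lambda h^{1+\kappa}=0 .$$
For $\kappa=0$, take $h=h_0$.

For $\kappa>0$, the function $h_0$ is a subsolution and a large constant $R\ge1$ is a supersolution. Choose $c>0$ so that $t\mapsto(c-V)t-\lambda t^{1+\kappa}$ is increasing on $[0,R]$. Since $(P+c)^{-1}$ preserves positivity, the iterates
$$h_{j+1}=(P+c)^{-1}\big((c-V)h_j-\lambda h_j^{1+\kappa}\big)$$
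increase to a weak solution $h\in S^2_1$ with $h_0\le h\le R$. It is smooth by (T1), (T2) and the chain rule, as in Step 4 of Section 5.

Finally, (12) shows that the quadratic forms of $P_h-\lambda$ and $P+V$ correspond under $f\mapsto hf$. ∎

### Proof of Theorem 3

**(a)** Some point of $U$ has a twisting covector. Apply Lemma 8 inside $U$, then Theorem 5 and Lemma 10. The eigenfunction $u/h$ vanishes on the simplex $K$.

**(b)** Localize near a fully twisted point. Such points form an open set, so Lemma 9 gives $m$ admissible sets with disjoint closures near it. Theorem 5 gives corresponding pairs $(u_i,V_i)$. With $V=\sum V_i$, we have $(P+V)u_i=0$ for every $i$. By Lemma 10, $P_h(u_i/h)=\lambda u_i/h$.

These equations involve $h$ only near the supports of the $u_i$. We may therefore replace $h$ by $\chi h+1-\chi$, where $0\le\chi\le1$ is a cutoff in $U$ equal to $1$ near those supports.

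**(c)** Take $u_i$ and $V$ as in (b), on $M$ itself, and put $u=\sum u_i$. Recall that $V=0$ on $\{u=0\}$. On $S_1^2$ let
$$\mathcal Q(f)=\int|\nabla f|^2+Vf^2 .$$
For each nodal domain $O$ of $u$, the function $u_O=u1_O$ is Lipschitz, and $\mathcal Q(u_O)=\mathcal Q(u,u_O)=0$. So $\mathcal Q$ vanishes on the span $\mathcal N$ of the $u_O$. By the min–max principle, the number $N=\dim\mathcal N$ of nodal domains is finite.

Choose $0\le\chi_j\in C_c^\infty(\{u\ne0\})$ with $\chi_j\to\infty$ locally uniformly on $\{u\ne0\}$. Set
$$\mathcal Q_j(f)=\mathcal Q(f)+\int\chi_ju^2\,|\nabla(f/u)|^2 .$$
This form also vanishes on $\mathcal N$. Each $u_i$ lies in its kernel, because $u_i/u$ is locally constant on $\{u\neq0\}$.

We claim that for large $j$, the form $\mathcal Q_j$ is positive definite on the $L^2$-orthogonal complement of $\mathcal N$. Otherwise, along a subsequence, there are $f_j\perp\mathcal N$ with $\|f_j\|_2=1$ and $\mathcal Q_j(f_j)\le0$. Then
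$$\int|\nabla f_j|^2+\int\chi_ju^2|\nabla(f_j/u)|^2\le\|V\|_\infty .$$
A further subsequence converges weakly in $S_1^2$ and strongly in $L^2$. Its limit $f$ satisfies $f\perp\mathcal N$, $\|f\|_2=1$, $\mathcal Q(f)\le0$, and $\nabla(f/u)=0$ on $\{u\ne0\}$.

By the bracket condition, $f/u$ is constant on each nodal domain. Orthogonality to $\mathcal N$ then forces $f=0$ on $\{u\ne0\}$. Hence $Vf=0$, and $\mathcal Q(f)\le0$ implies that $f$ is constant. So $f=0$, a contradiction.

Fix such a large $j$ and put $a=(1+\chi_j)^{1/2}$. Expand the squares and integrate the terms containing $\nabla(f^2)$ by parts. This gives
$$\mathcal Q_j(f)=\int|\nabla(af)|^2+V'(af)^2$$
for a smooth real function $V'$. Thus $P+V'$ has exactly $N$ nonpositive eigenvalues, and its kernel contains the $m$ functions $au_i$.

Apply Lemma 10 to $V'$. Then $P_h$ has exactly $N$ eigenvalues that are at most $\lambda$, and $\lambda$ has multiplicity at least $m$. If $k$ is the first index with $\lambda_k=\lambda$, then $N=k+\operatorname{mult}(\lambda_k)-1$. The eigenfunction $au/h$ has $N$ nodal domains. ∎

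### Proof of Theorem 1

On $\mathbb R^n$ with Lebesgue measure, take
$$Y_1=\partial_1,\qquad Y_2=\partial_2+x_1\partial_3+\dots+x_1^{n-2}\partial_n .$$
These fields are bracket generating, and $Y_1,Y_2,[Y_1,Y_2]$ are everywhere independent. So $\mathcal C=0$ and every point is fully twisted. By Theorem 3(b) with $\kappa=0$, the sub-Laplacian of $(Y,h^2dx)$ has an eigenfunction $\phi_0\in C_c^\infty$, for some $h$ with $h-1\in C_c^\infty$.

It remains to restore Lebesgue measure. Let $F(x')=\int(h^2-1)\,dx_n$. Choose $\vartheta\in C_c^\infty(\mathbb R)$ with $\int\vartheta=1$ and $\|F\|_\infty\|\vartheta\|_\infty<1$. Place its support so far out that $F(x')\vartheta(x_n)$ vanishes near the supports of $\phi_0$ and $h-1$. Replace $h^2$ by $h^2-F\vartheta$. This preserves positivity and the eigenfunction, and now $\int(h^2-1)\,dx_n=0$ for all $x'$.

The map
$$\Psi(x)=\Big(x',\ x_n+\int_{-\infty}^{x_n}\big(h^2(x',t)-1\big)\,dt\Big)$$
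is then a diffeomorphism, equal to the identity outside a compact set. Its Jacobian is $h^2$, so it sends $h^2dx$ to $dx$. Take $X_j=\Psi_*Y_j$ and $\phi=\phi_0\circ\Psi^{-1}$. Since $C_c^\infty$ lies in the domain of the Friedrichs extension, $P^s\phi=\lambda^s\phi$. ∎

For $n=3$, the fields of Theorem 1 are simply the Heisenberg fields written in other smooth coordinates.

## 8. Proof of Theorem 4

Lemma 9 and Theorem 5 show that (i) implies (ii).

Conversely, suppose that a nonempty open set $U$ contains no fully twisted point. Shrink $U$ so that $D$, $E$ and the Lie algebra generated by the sections of $E$ all have constant rank. The last rank is less than $n$. After shrinking again, Frobenius' theorem gives a function $t$ with $dt\ne0$ and $dt|_E=0$. By Hörmander's condition $dt^\sharp\not\equiv0$, so we may also assume that $a:=|dt^\sharp|^2>0$ on $U$.

The field $Z=dt^\sharp/a$ takes values in $\mathcal C$ and satisfies $Zt=1$. Hence bracketing with $Z$ preserves the sections of $D'=D\cap\ker dt$. Take a relatively compact coordinate box $U'\subset U$, with coordinates $(t,y)$ in which $Z=\partial_t$. For a suitable frame $(Y_j)$ of $D'$,
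$$|\nabla f|^2=a\Big(|\partial_tf|^2+\sum_j|Y_jf|^2\Big),\qquad[\partial_t,Y_j]=\sum_lc_{jl}Y_l .$$
From now on, norms and adjoints refer to $L^2(dy)$. The forms $q_t(f)=\sum\|Y_jf\|^2$ satisfy $|\dot q_t|\le Cq_t$, where the dot differentiates the coefficients.

Suppose that $0\ne u\in C_c^\infty(U')$ satisfies $|Pu|\le C|u|$. Define $h>0$ by $a\mu=h^2dt\,dy$, and put $f=hu$. The computation in (11) shows that
$$F:=f_{tt}-\sum_jY_j^*Y_jf\qquad\text{satisfies}\qquad|F|\le C|f| .$$
Translate $t$ so that its minimum on $\operatorname{supp}f$ is $0$. We conclude by the logarithmic convexity method of Agmon and Nirenberg [1]. Put
$$\mathcal M=\|f\|^2,\qquad I=\operatorname{Re}(f,f_t)=\tfrac12\mathcal M',\qquad\mathcal D(t)=\int_0^t\big(\|f_t\|^2+q_t(f)\big).$$
For $t>0$ we have $\mathcal D>0$ and $\mathcal M\le t\mathcal D$. Since
$$I'=\|f_t\|^2+q_t(f)+\operatorname{Re}(F,f),$$
we get $|I-\mathcal D|\le Ct^2\mathcal D$. So for small $t>0$ we have $I\ge\mathcal D/2>0$, and hence $\mathcal M>0$.

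Next,
$$\big(\|f_t\|^2-q_t(f)\big)'=2\operatorname{Re}(F,f_t)-\dot q_t(f).$$
Integration gives $\big|\|f_t\|^2-q_t(f)\big|\le C\mathcal D$. Therefore $I'\ge2\|f_t\|^2-CI$, and the Cauchy–Schwarz inequality yields
$$(I/\mathcal M)'\ge-C\,I/\mathcal M .$$
Thus $(\log\mathcal M)'=2I/\mathcal M$ stays bounded as $t\downarrow0$. This contradicts $\mathcal M(0)=0$. So (ii) fails for $U'$. ∎

For example, the product of the first Heisenberg group with $\mathbb R$ has no fully twisted point. Theorem 2 applies to it, but property (ii) fails.
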